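\documentclass[reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{conjecture}[dummy]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dual complexes of non-maximal degenerations]{Dual complexes of non-maximal Calabi--Yau degenerations are contractible}
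\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kulikov, the dual complex of a semistable $K$-trivial degeneration of K3 surfaces is a sphere if the degeneration is maximal, and a point or an interval otherwise. We prove the second half of this statement, up to homotopy, in every dimension: the dual complex of a non-maximal Kulikov degeneration of strict Calabi--Yau or hyperk\"ahler manifolds is contractible. We also prove a criterion for arbitrary dlt models, and show that the dual complex of an anticanonical simple normal crossing divisor is either a closed pseudomanifold or contractible.

The proof uses the Gross--Siebert mirror ring outside its usual range, to deform the Stanley--Reisner scheme of the dual complex. After a suitable birational modification of the degeneration, the general fibre of this deformation is rationally connected.
\end{abstract}

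\maketitle
\tableofcontents

\section*{Introduction}

Let $X\to C$ be a projective family of complex $n$-folds over a smooth pointed curve $(C,0)$, smooth away from $0$. It is a \emph{Kulikov degeneration} if $X$ is smooth, $K_X\sim 0$, and $X_0$ is a reduced simple normal crossing (snc) divisor. The dual complex $B=\DD(X_0)$ is the essential skeleton of the generic fibre and a deformation retract of its Berkovich space \cite{NX16}. The degeneration is \emph{maximal} if $\dim B=n$. The links of $B$ are dual complexes of log Calabi--Yau pairs. A manifold with trivial canonical bundle is \emph{strict Calabi--Yau} if it is simply connected and $h^i(\cO)=0$ for $0<i<n$.

Two conjectures govern the topology of these complexes.

\begin{conjecture}[Kontsevich; {\cite[Question 4]{KX16}}]\label{conj:KX}
The dual complex of a log Calabi--Yau pair is the quotient of a sphere by a finite group.
\end{conjecture}

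\begin{conjecture}[Kontsevich--Soibelman \cite{KS01}]\label{conj:KS}
For a maximal degeneration of strict Calabi--Yau manifolds, $B$ is a sphere.
\end{conjecture}

For character varieties, the homotopy form of Conjecture \ref{conj:KX} is closely tied to the weak geometric P=W conjecture. Simpson \cite{Sim16} proved the latter in rank two on punctured spheres, and Su \cite{Su23} proved it for very generic character varieties by a cell decomposition. See \cite{HS26} for later work on the full geometric P=W conjecture, and \cite{AB26,Su26} for log Calabi--Yau compactifications. The main obstacle identified in \cite[\S3.3]{Su23}, once no cell decomposition is available, is torsion in the homology of the dual complex. Koll\'ar and Xu single out the same obstacle in general. Hodge theory computes only rational homology.

Koll\'ar and Xu \cite{KX16} prove Conjectures \ref{conj:KX} and \ref{conj:KS} in low dimension. Further cases of Conjecture \ref{conj:KX} come from Mori fibre spaces \cite{Mau20,MM24}. This source of information is missing for degenerations, because a Calabi--Yau manifold is not uniruled.

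This paper concerns the non-maximal degenerations. For K3 surfaces, $B$ is then a point or an interval \cite{Kul77}. For strict Calabi--Yau and hyperk\"ahler manifolds of higher dimension, $B$ is simply connected and rationally acyclic; see \cite{NX16,KX16,KLSV18}. To our knowledge, its integral homology had not been determined in general.

\subsection*{Results}

Our main result determines the homotopy type. Hyperk\"ahler manifolds are assumed irreducible.

\begin{theorem}\label{thm:main}
Let $X\to C$ be a Kulikov degeneration with simply connected general fibre. If $B$ is rationally acyclic, then it is contractible. In particular, the dual complex of every non-maximal Kulikov degeneration of strict Calabi--Yau or hyperk\"ahler manifolds is contractible, and so is the Berkovich space of its generic fibre.
\end{theorem}

Kulikov models need not exist in higher dimension, but dlt models always exist after base change. Theorem \ref{thm:main} follows from a criterion that applies to all of them. The complex $B$ is a pseudomanifold with boundary. Let $B^\circ$ be the manifold obtained by removing the boundary and all cells of codimension at least three.

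\begin{theorem}\label{thm:dlt}
Let $X\to C$ be projective with connected fibres, and let $D$ be the reduced fibre over $0$. Suppose that $(X,D)$ is dlt and $K_X+D\sim0$. If $B=\DD(D)$ is rationally acyclic and $H_1(B^\circ;\Z)=0$, then $B$ is contractible.
\end{theorem}

The same method applies to pairs. For a log Calabi--Yau variety with an anticanonical snc compactification, the next theorem reduces the homotopy form of Conjecture \ref{conj:KX} to complexes without boundary.

\begin{theorem}\label{thm:pairs}
Let $(X,D)$ be a projective dlt pair with $D$ reduced and $K_X+D\sim 0$. Suppose that $\DD(D)$ has nonempty boundary. If $\DD(D)$ is orientable, or if $(X,D)$ is snc, then $\DD(D)$ is contractible.
\end{theorem}

The closest earlier result is \cite[Proposition 3]{KX16}, which gives contractibility for pairs of maximal intersection whose boundary divisor has a fractional part.

\noindent\textbf{Note.} We do not prove Conjecture \ref{conj:KX} or \ref{conj:KS} for complexes without boundary. Nor do we determine the homeomorphism type of $B$.

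\medskip

The idea is to replace the Calabi--Yau manifold by a rationally connected variety. The dual complex of a degeneration of rationally connected varieties is contractible, by de Fernex--Koll\'ar--Xu \cite{dFKX17}; see also Brown--Foster \cite{BF19}. Gross and Siebert \cite{GS} construct a flat deformation of the Stanley--Reisner ring of $B$. They are mainly interested in maximal degenerations, where it gives the mirror family, but their associativity theorem does not require maximality. We show that in our situation the general fibre is rationally connected, and that $B$ is a homotopy retract of the dual complex of the resolved mirror degeneration.

The difficulty is that the mirror might have log canonical centres in its general fibre. To exclude them directly, one would need nonvanishing results for many Gromov--Witten invariants. We compute only the simplest invariant, the one given by a $\PP^1$-link. This is enough to show that such a centre forces a positive concave function on some link of $B$. We then modify the original model birationally so that no such function exists (Theorem \ref{thm:positive}). For K3 surfaces, this step amounts to spreading out the singularities of the affine structure by flops.

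\subsection*{Organization}

Section \ref{sec:setup} fixes notation and collects facts from birational geometry. Section \ref{sec:positive} constructs the birational modification. Section \ref{sec:mirror} studies the deformation of the Stanley--Reisner ring. The three theorems are proved in Section \ref{sec:dual}, which ends with some open questions.

\section{Setup}\label{sec:setup}

\subsection{Models and their dual complexes}

We work in two settings.
\begin{itemize}
\item[(P)] $X$ is projective over a finitely generated extension $\kappa$ of $\C$.
\item[(D)] $X$ is projective, with connected fibres, over a smooth affine complex curve $C$, and $D$ is the reduced fibre over $0\in C$. We shrink $C$ freely.
\end{itemize}
Results of the minimal model program (MMP) over $\kappa$ follow from the relative results over $\C$ by spreading out.

A \emph{model} is a pair $(X,D)$ such that $D$ is reduced with $\Q$-Cartier components, $K_X+D\sim0$, and $(X,D)$ is qdlt. The last condition means that the pair is log canonical (lc) and that every lc centre of codimension $c$ lies on $c$ components of $D$ \cite[Proposition 34]{dFKX17}. The lc centres are called \emph{strata}. A stratum $W$ is normal, and adjunction makes it a model $(W,D_W)$ of type (P). We write $\Omega_W$ for its volume form and $W^\circ=W\setminus D_W$. A minimal stratum has canonical singularities and trivial canonical class, so it is not uniruled.

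Let $\Sigma$ be the cone complex of $(X,D)$, with one cone $\tau$ for each stratum $W_\tau$. Its support $N$ is the space of valuations of log discrepancy zero, which we call \emph{lc places}. It is the cone over the dual complex $B=\DD(D)$. Its PL structure is a crepant birational invariant \cite[Proposition 11]{dFKX17}. We write $N_\tau$ for the space of lc places of $W_\tau$; it is the cone over the link of $\tau$.

Stellar subdivisions of $\Sigma$ correspond to toroidal blow-ups, which are again models. Each new open stratum is isomorphic to an old one or is a Seifert torus bundle over one. Such subdivisions make all cones regular, without subdividing those that already are. The model is then dlt. Further subdivisions make $B$ a simplicial complex.

The dual complex of a model of type (P) has pure dimension and is connected unless it consists of two points. Its rational cohomology vanishes in all degrees strictly between zero and its dimension. See \cite[Theorem 2 and \S2]{KX16}. Consequently, in either setting, a \emph{facet} (a cone of codimension one) lies in one or two maximal cones. The facets of the first kind and their faces form the \emph{boundary} $\partial B$. All other cones are \emph{interior}, and $\Int B=B\setminus\partial B$.

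The manifold $B^\circ$ is the union of the interior open cells of codimension at most two. Subdivision removes from it only a subpolyhedron of codimension at least three, so $\pi_1(B^\circ)$ is a PL invariant. We call $B$ \emph{orientable} if $B^\circ$ is. In that case all links are orientable.

\subsection{Linking curves and concave functions}

The following lemma extends \cite[Theorem 4.5]{NXY19} to the case where the minimal strata are not points.

\begin{lemma}\label{lem:link}
Let $\rho$ be an interior facet and let $Z,Z'\subset W_\rho$ be the two minimal strata. Through a very general point of $W_\rho$, or of $Z$ or $Z'$, there passes exactly one rational curve $\ell\subset W_\rho$. It is smooth, has trivial normal bundle in $W_\rho$, and meets each of $Z,Z'$ transversally once. The pair $(X,D)$ is toroidal along $\ell$.
\end{lemma}

\begin{proof}
By \cite[4.37]{Kol13}, $(W_\rho,Z+Z')$ is crepant birational to $Z\times(\PP^1,0+\infty)$. Exceptional divisors over the klt variety $W_\rho$ are uniruled \cite{HM07}, so they cannot dominate $Z$. Hence the projection to $Z$ is a smooth $\PP^1$-fibration over an open set. Since $Z$ is not uniruled, this gives all claims but the last.

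The pair is toroidal at the generic points of $Z$ and $Z'$. At a codimension one point of $W_\rho^\circ$, pass to the local abelian cover that makes the components of $D$ Cartier. The preimage of $W_\rho$ is a minimal lc centre, hence normal, hence regular at this point. It is cut out by the components of $D$, so the cover is snc. The different of $W_\rho$ has coefficient zero here, so the inertia group acts trivially on the preimage of $W_\rho$. Thus $(X,D)$ is toroidal outside a subset of codimension two in $W_\rho$, which $\ell$ avoids.
\end{proof}

We call $\ell=\ell_\rho$ the \emph{linking curve} of $\rho$. Let $\varphi$ be a homogeneous rational PL function on $N$. Subdivide so that $\varphi$ is linear on cones, and put $E_\varphi=\sum\varphi(v_i)D_i$, where $v_i$ is the valuation of $D_i$. We call $\varphi$ \emph{convex} if $E_\varphi\cdot\ell\ge0$ for all linking curves, and \emph{concave} if $-\varphi$ is convex. By Lemma \ref{lem:link} and the usual toric computation, this does not depend on the subdivision. It is ordinary convexity in the following charts. If $\sigma=\rho+\mathbb R_{\geq0}v$ and $\sigma'=\rho+\mathbb R_{\geq0}v'$ are regular, embed $\sigma\cup\sigma'$ in a vector space by the relation
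\begin{equation}\label{eq:chart}
v+v'+\sum_{v_i\in\rho}(D_i\cdot\ell_\rho)\,v_i=0.
\end{equation}

\subsection{Facts from the minimal model program}

\begin{enumerate}
\item[(F1)] \emph{Let $L$ be ample on a model and let $w_1,\dots,w_l$ be divisorial lc places. The multigraded algebra of sections $f\in H^0(mL)$ with $w_j(f)\ge b_j$, for $m,b_j\ge0$, is finitely generated.}

Indeed, let $\pi\colon (X',D')\to X$ be a toroidal blow-up extracting the $w_j$ as divisors $E_j$. Choose a general $A\sim_\Q L+\epsilon D$. For small $\eta>0$, the class $\eta(\pi^*L-\sum b_jE_j)$ is the log canonical class of the klt pair with big boundary $D'-\eta\sum b_jE_j-\eta\epsilon\pi^*D+\eta\pi^*A$. Now apply \cite{BCHM10}. Such algebras are used systematically in \cite{BL26}.

\item[(F2)] \emph{Let $(X,D)$ be lc, with $D$ reduced, $K_X+D\sim0$ and $X\setminus D$ klt. It has a crepant dlt modification whose boundary components are $\Q$-Cartier and support a relatively ample divisor. The modification is an isomorphism wherever $(X,D)$ is already dlt with $\Q$-Cartier components.}

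Take a log resolution that is an isomorphism over the snc locus and has an exceptional relatively ample divisor. Let $\Theta$ be the sum of the strict transform of $D$ and all exceptional divisors. Then $K+\Theta\sim F$, with $F\geq0$ exceptional and containing no centre of an lc place. Take the relative ample model of $K+\Theta+H$, where $H$ is a small general relatively ample combination of components of $\Theta$. It contracts $F$ and is an isomorphism away from $F$. Since $H$ lies in the interior of a chamber, all boundary components are $\Q$-Cartier on it.
\end{enumerate}

We also use the following results on dual complexes. Preimages of divisors are taken with their reduced structure, and are snc on the resolutions considered.
\begin{enumerate}
\item[(F3)] If $(X,\Delta)$ is dlt and $\pi$ is a log resolution, then $\DD(\pi^{-1}\lfloor\Delta\rfloor)\simeq\DD(\lfloor\Delta\rfloor)$ \cite[Theorem 3]{dFKX17}.
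\item[(F4)] If $x$ is a point of a klt variety and $\pi$ is a log resolution, then $\DD(\pi^{-1}(x))$ is contractible \cite[Theorem 2]{dFKX17}.
\item[(F5)] A step of the MMP of a dlt pair $(X,D)$ preserves the homotopy type of $\DD(D)$ if some component of $D$ is positive on the contracted ray. The same holds if the MMP is run over a variety from which an effective divisor with support $D$ is pulled back \cite[Theorem 19, Corollary 22]{dFKX17}. If $(X,D)$ has a Fano contraction and a component of $D$ dominates the base, then $\DD(D)$ is contractible \cite[\S2]{KX16}.
\item[(F6)] Let $f\colon V\to Z$ be a projective surjection of smooth varieties with rationally connected general fibre. If $G\subset Z$ and $f^{-1}G$ are snc divisors, then $\DD(f^{-1}G)\simeq\DD(G)$.
\end{enumerate}
Statement (F6) is \cite[Theorem 41]{dFKX17} when $Z$ is a curve. The relative argument is that of \cite[\S5]{BF19}: run the MMP of $(V,f^{-1}G)$ over $Z$, use (F5), pass to the base of the resulting Mori fibre space by \cite[Proposition 40]{dFKX17}, and induct on the relative dimension.

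\subsection{A relatively affine model}

The next lemma is a polarized form of \cite[Theorem 49]{KX16}.

\begin{lemma}\label{lem:cut}
Let $(W,D_W)$ be a model of type {\rm(P)} with $D_W\neq0$, and let $L$ be ample. There are divisorial lc places $w_j$, rational numbers $c_j>0$, a crepant birational projective pair $(W',D')$, a contraction $q\colon W'\to Z_0$, and an effective $q$-ample $\Q$-divisor $G$ with support $D'$, such that:
\begin{enumerate}
\item for all rational $\lambda<1$ close to $1$, we have $W'=\Proj R_\lambda$, polarized by $L-\lambda G$, where
\[
R_\lambda=\bigoplus_m\{f\in H^0(W,mL): w_j(f)\ge m\lambda c_j\text{ for all }j\};
\]
\item every lc place is trivial on the function field of $Z_0$;
\item $W'\setminus G$ is isomorphic to an open subset of $W^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all choices of $(w_j,c_j)$ that include the components of $D_W$ and for which $R_1$ is nonzero in some positive degree. Choose one for which $Z_0=\Proj R_1$ has minimal dimension.

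Suppose that a divisorial lc place $w$ is nontrivial on the function field of $Z_0$. By (F1), the ratio $w(f)/\deg f$ attains a rational maximum $c$ on $R_1$. Impose the additional condition $w(f)\ge mc$. The valuation $w$ is trivial on the function field of the new $\Proj$, so this field has smaller transcendence degree. This contradiction proves (2).

By (F1), $\Proj R_\lambda$ is a fixed variety $W'$ for $\lambda<1$ close to $1$, and it maps to $Z_0$. It is a birational contraction of a toroidal blow-up of $W$, hence crepant. Let $G$ be the pushforward of $\sum c_jE_j$. Then $L-G$ is pulled back from $Z_0$ and $L-\lambda G$ is ample, so $G$ is $q$-ample.

On $W'\setminus G$, all sections of $mL$ are regular sections of the polarization, and those in $R_\lambda$ already generate it. Thus $W'\setminus G\to W$ is a morphism whose image avoids the base locus of $R_\lambda$. It is therefore an open immersion. The base locus contains $D_W$, which gives (3) and shows that $G$ has support $D'$.
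\end{proof}

\section{Positive models}\label{sec:positive}

\begin{definition}
A model is \emph{positive} if, for every nonzero interior cone $\tau$, every nonnegative concave function on $N_\tau$ is zero.
\end{definition}

For a rational surface with an anticanonical cycle, the condition says that the cycle is not negative semidefinite. This section proves the following.

\begin{theorem}\label{thm:positive}
Let $(X,D)$ be a model with orientable dual complex. There is a crepant birational positive model $(X',D')$ with $X'\setminus D'=X\setminus D$, which is dlt and has a simplicial dual complex. In setting {\rm(P)}, if $D$ is the support of an effective ample divisor, then so is $D'$.
\end{theorem}

\subsection{Two kinds of strata}

We call a stratum $W$ \emph{mobile} if $\Gm$ acts nontrivially on $W^\circ$, preserving $\Omega_W$ up to scalars. We call it \emph{of affine type} if there are $(W',D')$, $q$ and $G$ as in Lemma \ref{lem:cut}, satisfying (2), such that $W^\circ\dashrightarrow W'\setminus G$ is a morphism. Both properties depend only on $(W^\circ,\Omega_W)$.

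\begin{proposition}\label{prop:criterion}
Suppose that $B$ is orientable and that every stratum $W_\tau$, $\tau\ne0$, is minimal, mobile, or of affine type. Then the model is positive.
\end{proposition}

\begin{proof}
Let $\tau\neq0$ be interior, put $W=W_\tau$, and let $\delta\ge0$ be concave on $N_\tau$. We induct on $c=\dim N_\tau$. The case $c\le1$ is clear, so let $c\geq2$.

Suppose that $\delta$ vanishes at a nonzero point, lying in the interior of the cone given by $\tau'\supsetneq\tau$. The derivative of $\delta$ at this point is nonnegative and concave. It is therefore constant along the span of $\tau'$ and descends to $N_{\tau'}$, where it vanishes by induction. Since $N_\tau\setminus 0$ is connected, we obtain:
\begin{equation}\label{eq:minimum}
\text{a nonnegative concave function on $N_\tau$ with a nonzero zero vanishes identically.}
\end{equation}

\emph{The mobile case.} The components of $D_W$ are lc places, so they are $\Gm$-invariant. An ample divisor on $W$ is linearly equivalent to an invariant Weil divisor, because this holds on $W^\circ$. Hence $\Gm$ acts on its section ring, and so on $W$. It fixes the minimal strata pointwise, since they are not uniruled. It therefore preserves $\Omega_W$ and every linking curve.

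For a valuation $w$ and $a\in\mathbb R$, define $w_a(\sum f_i)=\min_i(w(f_i)+ai)$, where $f_i$ has weight $i$. This is a continuous action of $\mathbb R$ on $N_\tau$. On a maximal cone it is translation by the vector of weights on the normal directions of the corresponding minimal stratum. These vectors agree in the charts \eqref{eq:chart}, because an equivariant line bundle of degree zero on $\ell$ has equal weights at the two ends.

If $w$ has rational rank $c$, every $w_a$ has rational rank at least $c-1$. Its orbit thus avoids the cones of codimension two and is a complete straight line. A nonnegative concave function on a line is constant. By continuity, $\delta(w_a)=\delta(w)$ for all $w$. Taking $w=0$ gives a nonzero zero of $\delta$, and \eqref{eq:minimum} applies.

\emph{The affine case.} Let $F$ be the function field of $Z_0$. We first show that $Z_0$ is not uniruled. Let $(V,\Gamma)$ be a dlt modification of the generic fibre of $q$. By Kawamata--Viehweg vanishing, $H^i(V,\cO_V)=0$ for $i>0$. The complex $\DD(\Gamma)$ is the link of $\tau$, a closed orientable pseudomanifold of dimension $c-1$. Its cohomology injects into that of $\cO_\Gamma$, so $H^c(V,K_V)\neq0$. By Serre duality, $\dim V=c$.

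The residues of the volume form of $V$ at the geometric zero-dimensional strata form a top-dimensional cycle on the geometric dual complex. This cycle is a multiple of the fundamental class. The Galois group fixes that class, since the quotient $\DD(\Gamma)$ has nonzero top homology. After scaling by an element of $F$, all residues are therefore $\pm1$. It follows that the volume form of a minimal stratum $Z$ is pulled back from a rational form on $Z_0$, under the generically finite map $Z\dashrightarrow Z_0$. That form is regular on a resolution of $Z_0$, so $Z_0$ is not uniruled.

By \cite{HM07}, the map $W\dashrightarrow Z_0$ is now a proper morphism over an open subset of $Z_0$. All strata dominate $Z_0$, and linking curves lie in general fibres. Let $f\notin F$ be a regular function on the affine variety $(W'\setminus G)_F$, and set $\varphi(w)=\max(0,-w(f))$. On the generic fibre of a suitable toroidal blow-up, $1$ and $f$ are sections of $\cO(E_\varphi)$, and on each stratum at least one of them is not identically zero. Hence $\varphi$ is convex. It is nonzero because $f$ has a pole.

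Suppose $\delta\neq0$, so that $\delta>0$ away from the origin by \eqref{eq:minimum}. Put $a=\max\varphi/\delta$. Applying \eqref{eq:minimum} to $a\delta-\varphi$ gives $w(f)=-a\delta(w)$ for all $w$. Every rational function is a ratio of such functions $f$. Thus all lc places of $W$ are proportional, which contradicts $c\ge2$.
\end{proof}

\subsection{Degenerating a stratum}

We now replace one stratum by the special fibre of a test configuration, leaving its complement unchanged.

\begin{proposition}\label{prop:surgery}
Let $(X,D)$ be a dlt model and let $W=W_\tau\subsetneq X$ be a non-minimal stratum. There is a crepant birational model $(X',D')$ containing $X\setminus W$ as the complement of a union of components of $D'$, with the following property. Every stratum disjoint from $X\setminus W$ is mobile, or of affine type, or of dimension less than $\dim W$. In setting {\rm(P)}, if $D$ is the support of an effective ample divisor, then so is $D'$.
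\end{proposition}

\begin{proof}
Let $L$ be an ample divisor, chosen effective with support $D$ when we are proving the last assertion. Let $s$ be the coordinate on $\A^1$, scaled by $\Gm$.

\smallskip\noindent\textbf{Step 1. A test configuration.}
Apply Lemma \ref{lem:cut} to $(W,L|_W)$. Each $w_j$ is monomial at a stratum of $W$. Let $z_j$ be the monomial valuation on $X\times\A^1$ with the same weights, with weight $b$ on every component of $D$ containing $W$, and with $z_j(s)=1$. Let $\tilde R_\lambda$ be the algebra of sections $f$ of $mL$ on $X\times\A^1$ with $z_j(f)\ge m\lambda c_j$ for all $j$.

Restriction to $W\times0$ maps $\tilde R_\lambda$ to $R_\lambda$. Fix a closed rational interval of values of $\lambda$ on which Lemma \ref{lem:cut}(1) holds. For $b\gg0$, restriction is surjective in sufficiently divisible degrees for all these $\lambda$. Indeed, by (F1) it suffices to lift finitely many generators $f$, and any lift $\tilde f$ to $X$ satisfies $z_j(\tilde f)\geq\min(w_j(f),b)$.

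On a smaller interval, $\cY^\flat=\Proj\tilde R_\lambda$ is independent of $\lambda$. It is polarized by $L-\lambda\tilde G$, where $\tilde G$ is an effective $\Q$-Cartier divisor supported on $s=0$. By surjectivity, $\cY^\flat$ contains $W'$. Comparing two values of $\lambda$ shows that $\tilde G|_{W'}=G$. The variety $\cY^\flat$ is crepant birational to $(X\times\A^1,D\times\A^1+X\times0)$, with reduced boundary. Apply (F2) equivariantly to get a dlt modification $\cY\to\cY^\flat$, equal to $X\times\Gm$ over $s\ne0$.

Let $\cY_W$ be the closure of $W\times\Gm$. A component of its special fibre is an invariant divisorial valuation on the function field of $W\times\A^1$. It is fixed pointwise only if this valuation is $\operatorname{ord}_s$. Such a component $Q$ maps birationally to $W'$. The pullback of $\tilde G$ is supported on boundary components not containing $Q$, so $Q^\circ$ maps into $W'\setminus G$. Thus $Q$ is of affine type.

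\smallskip\noindent\textbf{Step 2. Making the stratum a divisor.}
Replace $\cY$ by its toroidal blow-up at the barycentre of $\tau$, and let $S$ be the exceptional divisor. If $\tau$ is a ray, put $S=\cY_W$. Each stratum of $S\cap\{s=0\}$ is fibred in toric varieties over a stratum of $\cY_W\cap\{s=0\}$. By Step 1, it has a nontrivial action of the product of $\Gm$ with the fibrewise torus, or it is of affine type, or it has dimension less than $\dim W$.

\smallskip\noindent\textbf{Step 3. A quotient.}
Choose $e$ such that $eS$ is Cartier, with equation $y$. Choose a $\Q$-divisor $A$, ample over $\A^1$, which differs from $L$ by boundary components, with small coefficients on the horizontal ones. Fix a small $\epsilon>0$ such that $A-\epsilon eS$ is also ample.

For an integer $M\gg0$, let $\cY_M$ be the normalized blow-up of the ideal $(y,s^M)$, and let $E$ be the resulting Cartier divisor. Then $A-\epsilon E$ is ample for every $M$, since $\cY_M$ is finite over $\PP(\cO(-eS)\oplus\cO)$. Put $\eta=s^M/y$, and let $V\subset\cY_M$ be the open set where $\eta\neq0,\infty$. Linearize the polarization by the invariant divisor
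\[
A_M=A-\epsilon E+\tfrac12\epsilon\dv(s^M).
\]
At fixed points with $\eta=0$ its weight is $\epsilon M/2+O(1)$, up to a common sign convention. At fixed points with $\eta=\infty$ it is $-\epsilon M/2+O(1)$. The error terms come from finitely many fixed loci of $\cY$ and do not depend on $M$.

Since $\eta$ has weight $M+O(1)$, a point of $V$ flows to $\eta=0$ in one direction. In the other direction it flows to $\eta=\infty$ or has no limit. A point outside $V$ has all its limits on one of these two loci. If it lies on $\eta=0$, it lies over $s=0$ and has both limits. By the Hilbert--Mumford criterion, $V$ is both the stable and the semistable locus. Hence $X'=V/\Gm$ is projective over the original base.

Over $s\ne0$ we have $V=(X\setminus W)\times\Gm$. The rest of $V$ is a Seifert $\Gm$-bundle over $S\cap\{s=0\}$. The blow-up is toroidal, so the boundary of $V$ is reduced and crepant. Its components are $\Q$-Cartier: locally, they are the supports of the pullbacks of the boundary components of $\cY$ other than $S$. An lc centre of codimension $c$ in $V\cap\{s=0\}$ lies over a stratum of codimension $c+1$ in $\cY$, and therefore on $c$ components. These properties descend to $X'$, because the stabilizers are finite and are trivial over $s\neq0$. Thus $X'$ is a model.

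\smallskip\noindent\textbf{Step 4. The new strata.}
A new stratum of $X'$ is the quotient by $\Gm$ of a Seifert $\Gm$-bundle over a stratum $Q$ of $S\cap\{s=0\}$. Suppose that the torus of Step 2 acts nontrivially on $Q$. Together with the scaling of the fibres, and after an isogeny, it acts on the bundle with general orbits of dimension at least two. The quotient is then mobile. If the torus acts trivially, the quotient maps birationally and crepantly to $Q$, preserving open strata. Step 2 gives the required alternatives.

Finally, $A_M|_V=A-\frac12\epsilon\dv(y)$ descends to an ample divisor on $X'$. If $L$ is effective with support $D$, this divisor is supported on $D'$. Its coefficients on the old components are positive. On the new ones they are positive for $M\gg0$, because $A-\frac12\epsilon eS$ has positive coefficient on $S$ and $\dv(y)=M\dv(s)$ on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
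Call a stratum $W_\tau$, $\tau\neq0$, \emph{bad} if it is not minimal, mobile, or of affine type. Make the model dlt, and let $j$ be the largest dimension of a bad stratum. Apply Proposition \ref{prop:surgery} to one such stratum. The open strata that survive are unchanged, and no new bad stratum has dimension at least $j$.

Restore the dlt property without subdividing regular cones. The new open strata are mobile or are copies of strata whose cones were not regular. The remaining bad strata of dimension $j$ have regular cones, so their number has decreased. By descending induction on $j$, we remove all bad strata. Further stellar subdivisions create none, and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{Deforming the Stanley--Reisner ring}\label{sec:mirror}

In this section, $(X,D)$ is a positive dlt model. Its dual complex $B$ is simplicial, orientable, rationally acyclic, and of positive dimension. In particular $\partial B\neq\emptyset$. In setting (P) we make two further assumptions: $D$ is the support of an effective ample divisor, and some complex projective model has the same function field and the same lc places as $(X,D)$.

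Let $R_0=\bigoplus_{p\in N(\Z)}\C\theta_p$ be the Stanley--Reisner ring of $B$. Thus $\theta_p\theta_q=\theta_{p+q}$ if $p$ and $q$ lie in a common cone, and $\theta_p\theta_q=0$ otherwise. Let $I\subset R_0$ be the ideal spanned by the $\theta_p$ with $p$ not in the boundary. By Reisner's criterion, $R_0$ is Cohen--Macaulay. Its canonical module is $I\cdot\omega_B$, where $\omega_B$ is the toric volume form on each component, signed by the orientation. See \cite[Chapter II]{Sta96} and \cite{Gra84}.

\subsection{The Gross--Siebert ring}

We recall the result we need. Let $(V,\sum D_i)$ be a complex snc pair, either projective, or projective and log smooth over $(C,0)$. Suppose that $K_V+\sum D_i\equiv\sum a_iD_i$ with all $a_i\ge0$. Consider the cone complex of the $D_i$ with $a_i=0$. For integral points $p,q,r$ of this complex and a curve class $A$, Gross and Siebert define a number $N^A_{pqr}\in\Q$. It is a virtual count of genus zero punctured maps $f$ of class $A$ with three points $x_p,x_q,x_{\rm out}$ of contact orders $p,q,-r$. The point $x_{\rm out}$ is constrained to map to an arbitrarily chosen point $z$ of the open stratum of $r$. The obstruction theory, relative to a stack of pure dimension zero, is given by $H^*(f^*\Theta(-x_{\rm out}))$, where $\Theta$ is the log tangent bundle.

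\begin{theorem}[{\cite[\S\S1.2--1.3 and \S3]{GS}}]\label{thm:GS}
The rule $\theta_p\theta_q=\sum_{r,A}N^A_{pqr}t^A\theta_r$ defines a commutative associative algebra with unit $\theta_0$, modulo every monomial ideal of finite colength in the ring of curve classes. The terms with $A=0$ give the Stanley--Reisner product. Moreover, $N^A_{pqr}=0$ unless
\begin{equation}\label{eq:balance}
A\cdot D_i=p_i+q_i-r_i\quad\text{for all }i.
\end{equation}
\end{theorem}

No zero-dimensional stratum is required in this theorem.

\begin{proposition}\label{prop:deformation}
There is a finitely generated flat algebra $R$ over a smooth affine curve with local parameter $u$, such that $R/uR=R_0$ and the following holds. For every interior facet $\rho$, with $v,v'$ as in \eqref{eq:chart}, there are integral points $p\in v+\rho$, $p'\in v'+\rho$, $r\in\rho$ with $p+p'=r$ in the chart \eqref{eq:chart}, and lifts of the corresponding monomials, such that
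\begin{equation}\label{eq:facet}
\theta_p\theta_{p'}\equiv a\,u^e\theta_r \pmod{u^{e+1}}\qquad\text{for some }a\in\C^\times,\ e>0.
\end{equation}
The algebra is graded, with $\deg\theta_p>0$ for $p\ne0$. In setting {\rm(D)}, $\deg u=0$. In setting {\rm(P)}, the curve is $\A^1$ and $\deg u=1$.
\end{proposition}

\begin{proof}
Take a log resolution $V\to X$ that is an isomorphism over the snc locus, and include all exceptional divisors in its boundary. The $a_i$ are the log discrepancies, so the cone complex in Theorem \ref{thm:GS} is $\Sigma$. By Lemma \ref{lem:link}, linking curves avoid the exceptional divisors.

In setting (D), choose an ample divisor $H$ on $V$ and put $t^A=u^{H\cdot A}$. By \eqref{eq:balance}, pairing with the fibre over $0$ defines a grading. We obtain a flat graded algebra over $\C[[u]]$. It is a point of a multigraded Hilbert scheme. By Artin approximation we may replace it with a family over a curve, agreeing with it to any prescribed order.

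In setting (P), spread $V$ out to a complex projective snc pair over a projective model $Z_0$ of $\kappa$. Include enough vertical divisors in the boundary to support the divisor of the volume form. All vertical divisors have positive log discrepancy. We can arrange that the boundary supports a relatively ample divisor $H$ with positive coefficients on the components of $D$. Put $t^A=u^{H\cdot A}$ if $A$ is contracted in $Z_0$, and $t^A=0$ otherwise. By \eqref{eq:balance}, pairing with $H$ defines a positive grading with $\deg u=1$. All products are then finite sums, so $R$ is defined over $\C[u]$.

It remains to prove \eqref{eq:facet}. Put $e=H\cdot\ell_\rho$. Only finitely many relevant effective classes satisfy $H\cdot A\le e$. Take $p=v+m$ and $p'=v'+m$, where all coordinates of $m\in\rho$ are large. Consider a punctured map contributing to $N^A_{pp'r}$ with $H\cdot A\le e$. By \eqref{eq:balance}, all $\rho$-coordinates of $r$ are positive. We may therefore take $z$ to be a very general point of $W_\rho$, $Z$ or $Z'$.

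Consider a node on the path from $x_{\rm out}$ to $x_p$ or $x_{p'}$. Its contact order with $D_i$, directed away from $x_{\rm out}$, is the sum of the contact orders of the marked points beyond it, minus the degree of $D_i$ on the subcurve beyond it. For $v_i\in\rho$ this is positive, by the choice of $m$. The puncture also has nonzero contact with these divisors. Hence all components on both paths map into $W_\rho$.

These paths connect $z$ to both $Z$ and $Z'$. So they contain a nonconstant rational component through $z$, whose image is $\ell_\rho$ by Lemma \ref{lem:link}. It follows that $A=[\ell_\rho]$, and \eqref{eq:balance} gives $r=p+p'$ in the chart \eqref{eq:chart}.

For this $A$ and $r$, the three special points have distinct images. By stability, the underlying map is an isomorphism onto $\ell_\rho$. A punctured lift exists: its base monoid is that of $V$ at $z$, and it only requires isomorphisms
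\[
\cO(D_i)|_{\ell_\rho}\cong\cO(p_ix_p+p'_ix_{p'}-r_ix_{\rm out}),\qquad v_i\in\rho,
\]
which exist by \eqref{eq:balance}. With this base monoid the evaluation at $x_{\rm out}$ is strict, so the point constraint leaves the moduli space nonempty. The bundle $\Theta|_{\ell_\rho}$ is an iterated extension of trivial bundles, so $H^*(f^*\Theta(-x_{\rm out}))=0$. The virtual class is thus the fundamental class of a nonempty zero-dimensional stack, and $N^A_{pp'r}>0$.
\end{proof}

\subsection{Singularities of the deformation}

Put $\cS=\Spec R$ and $\cS_0=\Spec R_0$. Let $\cS_\tau\subset\cS_0$ be the coordinate subspace of a cone $\tau$. The next proof is the only place where positivity is used.

\begin{proposition}\label{prop:klt}
The variety $\cS$ is normal and Cohen--Macaulay. Near $\cS_0\setminus V(I)$ it is Gorenstein and klt, and $(\cS,\cS_0)$ is lc.
\end{proposition}

\begin{proof}
By the grading, it suffices to work near $\cS_0$, which is reduced and Cohen--Macaulay. In codimension one, $\cS_0$ is singular only along the $\cS_\rho$ with $\rho$ an interior facet. There \eqref{eq:facet} gives transversal singularities $xy=u^e$. This proves the first assertion. Away from $V(I)$, the scheme $\cS_0$ is Gorenstein and semi-log canonical, with lc centres $\cS_\tau$. Inversion of adjunction \cite{Kaw07} shows that $(\cS,\cS_0)$ is lc there.

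Suppose that $\cS$ is not klt there. Its non-klt locus meets $\cS_0$ in a union of lc centres. Localize at the generic point $\eta$ of a maximal one, $\cS_\tau$. It has codimension at least two in $\cS_0$. We will construct a positive concave function on $N_\tau$.

Take a dlt modification of $(\cS,0)$ with reduced exceptional divisor $E$, and pass to the relative ample model of $K+(1-\epsilon)E$. We obtain $\pi\colon\cS'\to\cS$, where $\cS'$ is klt, $K_{\cS'}+E=\pi^*K_\cS$, and $-E$ is $\pi$-ample and nonzero. Since $(\cS,\cS_0)$ is lc, no component of $E$ lies over $u=0$. So the special fibre $\cS_0'$ is birational to $\cS_0$ on each component, and $E\cap\cS_0'$ lies over $\eta$.

Let $\sigma\supset\tau$ be a maximal cone, and let $\cS'_\sigma$ be the normalized strict transform of $\cS_\sigma$. Write $E|_{\cS'_\sigma}=\sum e_\nu[\nu]$. The different is integral and is positive along each $\nu$. Hence each $\nu$ is an lc place of the toric pair $\cS_\sigma$, that is, a monomial valuation centred at $\eta$. Thus $\cS'_\sigma$ is the toric blow-up with Newton polyhedron $\{\delta\ge1\}\subset\sigma/\tau$, where
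\[
\delta=\min_\nu \nu/e_\nu .
\]
On a face of $\sigma$, the function $\delta$ is determined by the restriction of the ideal $\pi_*\cO(-mE)$ to the corresponding subspace, for $m$ divisible. These functions therefore glue to a function $\delta$ on $N_\tau$. It is positive away from the origin and concave on each cone.

Now let $\rho=\sigma\cap\sigma'$ be a facet containing $\tau$. Fix a maximal domain of linearity of $\delta|_\rho$. It corresponds to a codimension one point $\zeta$ of the strict transform $\Gamma$ of $\cS_\rho$, lying on $E$. Let $\delta_\sigma$ and $\delta_{\sigma'}$ be the linear functions that equal $\delta$ on the two sides of this domain.

Transversally at $\zeta$, the fibre $\cS_0'$ is a surface with double curve $\Gamma$. The point $\zeta$ is not an lc centre of $\cS_0'$, because the pair stays lc after adding the $\Q$-Cartier divisor $E$. By \cite[Theorem 4.23]{KSB88}, the index one cover of $\cS_0'$ at $\zeta$ is a normal crossing. The index one cover of $\cS'$ therefore has an equation
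\[
xy=u^ef(z)+O(u^{e+1}),\qquad f\neq0,
\]
where $z$ is a parameter on the double curve. The exponent $e$ is that of \eqref{eq:facet}, since it is determined by the singularity at the generic point of $\Gamma$. At that point $\theta_p/x$ and $\theta_{p'}/y$ are units, and on the double curve their product is $a\theta_r/f$.

Let $\gamma>0$ be the order of $E$ along the double curve at $z=0$. The divisors of the monomials on the toric varieties $\cS'_\sigma$ and $\cS'_{\sigma'}$ show that $\theta_p/x$, $\theta_{p'}/y$ and $\theta_r$ have orders $\gamma\delta_\sigma(p)$, $\gamma\delta_{\sigma'}(p')$ and $\gamma\delta_\sigma(r)$ at $z=0$. Since $f$ is regular,
\[
\delta_\sigma(p)+\delta_{\sigma'}(p')\le\delta_\sigma(r).
\]
As $p+p'=r$, this is concavity across $\rho$. The existence of $\delta$ contradicts the positivity of $(X,D)$.
\end{proof}

Along the boundary we need only a weaker statement. Its proof is a variant of a standard Frobenius argument; compare \cite{FW89}.

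\begin{proposition}\label{prop:rational}
The variety $\cS$ has rational singularities.
\end{proposition}

\begin{proof}
Let $J\subset\omega_\cS$ be the pushforward of the canonical sheaf of a resolution. By Kempf's criterion, we must show that $J=\omega_\cS$. By the grading and Nakayama's lemma, it suffices to show that the image $J_0$ of $J$ in $\omega_\cS/u\omega_\cS=I\omega_B$ is everything. By Proposition \ref{prop:klt}, the cokernel is supported on $V(I)$. Hence $I^m\omega_B\subset J_0$ for some $m$.

Reduce modulo a large prime $l$. The sheaf $J$ is stable under the Cartier operator $\mathrm C$. The Cartier operator of $\cS_0$ is induced by $\alpha\mapsto \mathrm C(u^{l-1}\alpha)$, so it preserves $J_0$. It sends $g^l\omega_B$ to $g\omega_B$ for $g\in I$. Since $g^{l^i}\omega_B\in J_0$ for large $i$, we get $g\omega_B\in J_0$. Thus the cokernel vanishes modulo all large primes, and hence in characteristic zero.
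\end{proof}

\section{Dual complexes of Calabi--Yau degenerations}\label{sec:dual}

\subsection{Comparison with the mirror}

We keep the assumptions of Section \ref{sec:mirror}. Put $\cP=\Proj R$ and $\cP_0=\Proj R_0$, with toric strata $\cP_\tau$. Taking the quotient by $\Gm$ in Proposition \ref{prop:klt} shows that, near $\cP_0\setminus V(I)$, the variety $\cP$ is klt and $(\cP,\cP_0)$ is lc. Let $\pi\colon\tilde\cP\to\cP$ be a log resolution, and let $\tilde\cP_0$ be the reduced preimage of $\cP_0$.

\begin{proposition}\label{prop:retract}
The inclusion $\Int B\to B$ factors, up to homotopy, through $\DD(\tilde\cP_0)$.
\end{proposition}

\begin{proof}
Send a stratum $W$ of $\tilde\cP_0$ to the smallest simplex $\tau(W)$ with $\pi(W)\subset\cP_{\tau(W)}$. This map of posets gives a map $\DD(\tilde\cP_0)\to B$. The poset of interior simplices has the homotopy type of $\Int B$. It therefore suffices to show that the map is a homotopy equivalence over this subposet. By Quillen's Theorem A, we must show that the subcomplex $\{W:\tau(W)\supset\tau\}$ is contractible for each interior $\tau$.

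This is the dual complex over an open set $U\subset\cP$ that meets $\cP_0$ in the union of the open strata of the simplices containing $\tau$. Since $U$ is klt, we can extract an lc place with centre $\cP_\tau\cap U$ as an anti-ample exceptional divisor. Then take a $\Q$-factorial dlt modification $(V,\Gamma)$. By (F3), our complex is homotopy equivalent to $\DD(\Gamma)$. Every stratum of $\Gamma$ maps onto some $\cP_{\tau'}\cap U$ with $\tau'\supset\tau$, so we may localize at the generic point $\eta$ of $\cP_\tau$. The fibre over $\eta$ is a union $F$ of components of $\Gamma$, and $\DD(F)$ is contractible by (F3) and (F4).

Let $W\not\subset F$ be a stratum, with image $\cP_{\tau'}$. The strata that are minimal among those dominating $\cP_{\tau'}$ are birational to each other over $\cP_{\tau'}$ \cite[4.40]{Kol13}. One of them lies in the strict transform of a toric component of $\cP_0$. It is given by a monomial valuation of maximal rank, so it is birational to $\cP_{\tau'}$. Hence the generic fibre of $W\to\cP_{\tau'}$ is a log Calabi--Yau pair with a zero-dimensional stratum that is a rational point. It is therefore geometrically integral, and it is rationally connected by \cite[\S2]{KX16}.

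The toric variety $\cP_{\tau'}$ is klt. So (F3), (F4) and (F6) show that $\DD(F|_W)$ is contractible. This is the link in $\DD(F)$ of the cell of $W$. Since all these links are contractible, $\DD(F)\subset\DD(\Gamma)$ is a homotopy equivalence.
\end{proof}

\subsection{Log Calabi--Yau pairs}

\begin{proposition}\label{prop:pairs}
Let $(X,D)$ be a complex model with orientable dual complex $B$.
\begin{enumerate}
\item The inclusion $\Int B\to B$ is a homotopy equivalence.
\item In setting {\rm(P)}, if $\partial B\ne\emptyset$ or $B$ is a point, then $B$ is contractible.
\end{enumerate}
\end{proposition}

\begin{proof}
We induct on $\dim B$, the case $\dim B=0$ being clear. We may assume that $B$ is simplicial. The link of a nonempty boundary simplex is a point or has nonempty boundary. By induction, its interior is contractible. Quillen's Theorem A now gives (1).

For (2), apply Lemma \ref{lem:cut}, pass to the generic fibre of $q$, and apply (F2) and Theorem \ref{thm:positive}. This does not change the PL space $B$, which is rationally acyclic because it has boundary. We are now in the situation of Section \ref{sec:mirror}. By (1) and Proposition \ref{prop:retract}, it suffices to show that $\DD(\tilde\cP_0)$ is contractible.

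Put $c=\dim\cP\geq2$. Let $A$ be the ample $\Q$-divisor defined by $u$, whose support is $\cP_0$. For divisible $m$, the number $h^0(mA)$ counts the integral points of $N$ of degree at most $m$. Since $\omega_R/u\omega_R=I\omega_B$, the number $h^0(K_\cP+\cP_0+mA)$ counts those not on the boundary. The difference is asymptotic to a positive multiple of $m^{c-1}$. Hence $(K_\cP+\cP_0)\cdot A^{c-1}<0$, and $K_{\tilde\cP}+\tilde\cP_0$ is not pseudoeffective.

Run the MMP of $(\tilde\cP,\tilde\cP_0)$, first over $\cP$, and then with scaling of the pullback of $A$. This pullback is big and nef with support $\tilde\cP_0$, so the program ends in a Fano contraction by \cite{BCHM10}. In the second phase, the transform of $A$ is positive on every contracted ray, including the last. By (F5), $\DD(\tilde\cP_0)$ is contractible.
\end{proof}

\subsection{Rational connectedness of the mirror}

We use one more known result. Let $(Y,D_Y)$ be a projective lc pair with $D_Y$ reduced and $K_Y+D_Y\sim0$. By Campana--P\u aun \cite{CP19},
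\begin{equation}\label{eq:CP}
\text{every rank one subsheaf of a tensor power of $\Omega^1_Y(\log D_Y)$ has degree $\le0$}
\end{equation}
for every polarization. All sheaves here and below are taken reflexive.

\begin{proposition}\label{prop:RC}
In setting {\rm(D)} of Section \ref{sec:mirror}, suppose that $H_1(B^\circ;\Z)=0$. Then a resolution $\tilde P$ of the geometric generic fibre $P$ of $\cP$ is rationally connected.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:rational}, the cone over $P$ has rational singularities. Hence
\begin{equation}\label{eq:vanishing}
H^i(\tilde P,\cO)=0\quad\text{for all } i>0.
\end{equation}
Suppose that the maximal rationally connected quotient of $\tilde P$ has dimension $d>0$. Its canonical class is pseudoeffective \cite{GHS03,BDPP13}. Its pullback saturates to a pseudoeffective line bundle $\tilde\cF\subset\Omega^d_{\tilde P}$. We will show that $\tilde\cF$ has a section, contradicting \eqref{eq:vanishing}.

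A finite base change in $u$ preserves the form of \eqref{eq:facet}, and hence all results of Section \ref{sec:mirror}. So we may assume that $\tilde\cF$ is defined over the base curve and that $\cP$ has a semistable resolution. Outside a subset of codimension two in $\cP_0$, the family is toroidal near $\cP_0$. Extend $\tilde\cF$ to a saturated rank one subsheaf $\cF$ of the relative log $d$-forms on $\cP$.

\smallskip\noindent\textbf{Step 1. The sheaf $\cF$ is torsion.}
On each toric component $\cP_\sigma$, the log forms embed in a trivial bundle. Since $\cF$ is saturated, it has degree at most zero on a general complete intersection curve in $\cP_\sigma$. The sum of these degrees is its degree on $P$, which is nonnegative. So all of them are zero. Therefore, outside codimension two in $\cP_0$, the sheaf $\cF$ is a subbundle, generated on each $\cP_\sigma$ by a torus-invariant form.

By \eqref{eq:facet}, invariant forms on adjacent components are identified along their intersection. These generators thus define a rank one local system $\chi$ on the graph of maximal cones and interior facets.

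Let $H$ be the pullback to $\tilde P$ of an ample class, and put $k=\dim P$. Since $\tilde\cF\cdot H^{k-1}=0$, the movable part of the divisorial Zariski decomposition \cite{Nak04} of $\tilde\cF$ is numerically trivial, and the negative part is exceptional over $P$. By \eqref{eq:vanishing}, some power $\tilde\cF^m$ has a section $\beta$ with exceptional zero divisor. On $\cP$, the divisor of $\beta$ is vertical and has degree zero on every $\cP_\sigma$, so it is a multiple of $\cP_0$. After rescaling, $\beta$ generates $\cF^{[m]}$.

\smallskip\noindent\textbf{Step 2. If $\tau$ is interior of codimension two, then $\cF$ is invertible at the generic point $\eta$ of $\cP_\tau$.}
Localize at $\eta$, where $\cP$ is a canonical Gorenstein threefold germ. The relative MMP of a semistable resolution gives a $\Q$-factorial terminal crepant model $\cP'$ with reduced dlt special fibre. Let $\cF'$ be the saturated extension of $\cF$ to $\cP'$. Write the divisor of $\beta$, as a section of $\cF'^{[m]}$, as $E_h+E_v$, with $E_h$ horizontal and $E_v$ vertical. Since $\beta$ is regular on $\tilde P$, we have $E_h\ge0$. By Step 1, $E_v$ is supported on the surfaces $S$ lying over $\eta$.

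Let $A$ be relatively ample. On such a surface, the sheaf of relative log one-forms is an extension of $\Omega^1_S(\log D_S)$ by a trivial bundle. Hence \eqref{eq:CP} gives
\begin{equation}\label{eq:surface}
(E_h+E_v)\cdot A\cdot S\le0.
\end{equation}
The matrix $(A\cdot S\cdot S')$ is negative definite, with nonnegative entries off the diagonal. It follows that $E_v\ge0$.

Any other component $Y$ of the special fibre is crepant birational to a toric pair, on which $\beta$ restricts to an invariant tensor. This tensor does not vanish along any prime divisor of $Y$. Indeed, such a divisor has log discrepancy zero or one, so it can be extracted crepantly from a projective toric variety; a zero along it would then contradict \eqref{eq:CP}. Thus $E_h+E_v$ is disjoint from all these components.

Since the special fibre is principal, we now have $\sum_S E_v\cdot A\cdot S=0$. By \eqref{eq:surface}, every term is zero, so $E_v=0$. Then \eqref{eq:surface} shows that $E_h$ meets no $S$, so $E_h=0$. Hence $\cF'$ is torsion. On a Gorenstein terminal threefold, every $\Q$-Cartier Weil divisor is Cartier \cite[Lemma 5.1]{Kaw88}. By the basepoint-free theorem, $\cF'$ descends to a line bundle at $\eta$.

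\smallskip\noindent\textbf{Step 3. Conclusion.}
By Step 2, $\chi$ has trivial monodromy around every interior cone of codimension two. It therefore defines a character of $H_1(B^\circ;\Z)$, and is trivial.

Consider the cyclic cover of $\cP$ defined by the torsion sheaf $\cF$, of degree equal to its order on $P$. It is normal and has connected fibres. By Grothendieck's connectedness theorem, its special fibre remains connected after removing a subset of codimension two. On the other hand, the cover splits over the complement of such a subset of $\cP_0$, because $\chi$ is trivial. Its degree is therefore one. So $\beta$ is, up to a scalar, the $m$-th power of a $d$-form. That form is regular on $\tilde P$ because $\beta$ is, which contradicts \eqref{eq:vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dlt}]
We may assume that $\dim B>0$. Since $H_1(B^\circ;\Z)=0$, the complex $B$ is orientable. By a small $\Q$-factorialization and Theorem \ref{thm:positive}, we may assume that we are in the situation of Section \ref{sec:mirror}. By Proposition \ref{prop:RC} and (F6), $\DD(\tilde\cP_0)$ is contractible. By Proposition \ref{prop:retract}, the inclusion $\Int B\to B$ is null-homotopic. By Proposition \ref{prop:pairs}(1), it is a homotopy equivalence.
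\end{proof}

\subsection{Kulikov degenerations}

To verify the hypothesis on $B^\circ$, we adapt the Lefschetz argument of \cite{KX16}.

\begin{lemma}\label{lem:lefschetz}
Let $(W,D_W)$ be a complex projective snc pair with $K_W+D_W\sim0$ and $\dim\DD(D_W)\ge2$. Every finite \'etale cover of $D_W$ extends to $W$.
\end{lemma}

\begin{proof}
The map $\pi_1(D_W)\to\pi_1(W)$ is a crepant birational invariant of projective dlt pairs. To see this, compute it on a log resolution, using the union of the divisors of log discrepancy zero. Fundamental groups of klt varieties are birational invariants \cite{Tak03}. By van Kampen's theorem, the map is thus unchanged by a resolution that modifies all strata birationally. It is also unchanged by blowing up a stratum of an snc pair. Weak factorization gives the claim.

We may therefore replace $W$ by a dlt modification of the variety $W'$ of Lemma \ref{lem:cut}. The complement of its boundary is $U=W'\setminus G$, which is smooth by Lemma \ref{lem:cut}(3). By Lemma \ref{lem:cut}(2), the relative dimension of $q$ is at least three.

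Choose a metric on a multiple of $G$ whose curvature is positive along the fibres of $q$, and let $\sigma_G$ be the canonical section. The function $-\log\|\sigma_G\|$ is an exhaustion of $U$, and its Levi form has at least three positive eigenvalues everywhere. By Morse theory, $U$ is obtained from a neighbourhood of infinity by attaching cells of dimension at least three. A cover of the boundary extends to a neighbourhood of the boundary, and hence across $U$.
\end{proof}

\begin{lemma}\label{lem:covers}
Let $(X,D)$ be a complex snc model. Every finite cover of $B^\circ$ induces a finite \'etale cover of $D$, which is trivial only if the original cover is.
\end{lemma}

\begin{proof}
Let $\tau$ be a cell of codimension at most two. The intersection of its open star with $B^\circ$ is simply connected. Over $W_\tau$, take the trivial cover indexed by the sheets over this intersection. These covers glue to a cover of the union of these strata, from which the original cover can be recovered. Extend it over the remaining strata, in order of increasing dimension, by Lemma \ref{lem:lefschetz}.
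\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $X_0$ is reduced and $X$ is smooth, $\pi_1(X_t)\to\pi_1(X_0)$ is surjective. So $X_0$ is simply connected. By Lemma \ref{lem:covers}, $B^\circ$ has no nontrivial finite cover, and hence $H_1(B^\circ;\Z)=0$. Theorem \ref{thm:dlt} gives the first assertion.

For the second, recall that $H^i(B;\Q)$ is the weight zero part of the limit mixed Hodge structure on $H^i(X_t)$. Its dimension is at most $h^i(X_t,\cO)$. For a strict Calabi--Yau manifold with $\dim B<n$, it thus vanishes for all $i>0$.

For a hyperk\"ahler manifold, it vanishes in odd degrees. In degree $2j\leq n$, the piece $\operatorname{Gr}^0_F$ comes from the Hodge substructure $\operatorname{Sym}^jH^2\subset H^{2j}$; see \cite{KLSV18}. Hence $H^{2j}(B;\Q)=\operatorname{Sym}^jH^2(B;\Q)$. If $\dim B<n$, this vanishes for $2j=n$, and therefore for all $j>0$. The statement about the Berkovich space follows from \cite{NX16}.
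\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
The orientable case is Proposition \ref{prop:pairs}(2), after a small $\Q$-factorialization. Suppose that $(X,D)$ is snc and that $B$ is not orientable, so $\dim B\ge2$. By Lemmas \ref{lem:lefschetz} and \ref{lem:covers}, the orientation cover of $B^\circ$ comes from an \'etale double cover of $X$. The dual complex of this cover is orientable and has boundary, so it is contractible. Its quotient $B$ is contractible by \cite{Oli76}.
\end{proof}

\subsection{Further directions}

Three questions remain.
\begin{enumerate}
\item In Theorem \ref{thm:main}, is $B$ homeomorphic to a ball? This involves the interior links, which are closed and fall under Conjecture \ref{conj:KX}.
\item Does $H_1(B^\circ;\Z)$ vanish for every dlt degeneration with smooth simply connected general fibre? If so, Theorem \ref{thm:dlt} would remove the Kulikov hypothesis from Theorem \ref{thm:main}.
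\item For complexes without boundary, the proofs of Theorem \ref{thm:positive} and of the local assertions in Proposition \ref{prop:klt} still apply. For a degeneration, however, the mirror is then no longer rationally connected. Conjecture \ref{conj:KS} will need a different way to extract integral information from it.
\end{enumerate}

\end{document}
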